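\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[bookmarks]{hyperref}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[pro]{Remark}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{exa}[pro]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Rs}{{}^*\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jv}{\langle V\rangle}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Singular continuous spectrum on semialgebraic sets]{Absence of singular continuous spectrum on semialgebraic sets}
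\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Semialgebraic sets, singular domains, Schr\"odinger operators, Mourre estimate, Lipschitz stratifications}

\begin{document}
\begin{abstract}
Let $\Omega$ be an open semialgebraic subset of $\R^n$, which may be unbounded and singular, and let $V$ be a semialgebraic potential, bounded or with singularities of Coulomb type. We prove that, for $n=2,3$, the Dirichlet realization of $-\Delta+V$ on $\Omega$ has no singular continuous spectrum and that its eigenvalues have countable closure. The same holds for every $n$ if the cross-sections at infinity of dimension at least two have altogether countably many eigenvalues, as is the case for the Laplacian of any polyhedral domain.
\end{abstract}
\maketitle

\section{Introduction}
The Poincar\'e inequality for $p=2$ is a statement about the spectrum of the Laplacian. A.~Valette and G.~Valette \cite{vv} proved it on all bounded connected subanalytic open sets, and proposed tame sets as a setting for partial differential equations in which nothing has to be assumed about the boundary. On unbounded sets continuous spectrum appears, and the first question, on which scattering theory depends, is whether it is absolutely continuous. We study this question for
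$$H=-\Delta+V \quad\mbox{on } L^2(\Omega),\quad\mbox{with form domain } H^1_0(\Omega),$$
where $\Omega\subset\R^n$, $n\ge2$, is open and semialgebraic, and $V:\R^n\to\R$ is a semialgebraic function such that, for some $p>1$,
\begin{equation}\label{hyp}
\int_{\R^n}|V|^p|u|^2\le C\|u\|^2_{H^1(\R^n)}.
\end{equation}
Bounded potentials and sums of Coulomb potentials satisfy (\ref{hyp}).

Without tameness, singular continuous spectrum occurs even for potentials tending to zero \cite{pe,ki}. Its absence is known when the geometry at infinity follows a given model, for instance for $N$-body systems \cite{bc,mou,pss}, including hard cores \cite{aiis}, for potentials of order zero \cite{he,ach}, and for asymptotically straight tubes \cite{kt}. A semialgebraic pair $(\Omega,V)$ follows no such model. Already in $\R^3$, it may combine horns, tubes, cracks, and curved layers of variable width, with singularities running off to infinity, and the transverse eigenvalues, which usually serve as thresholds, may fill intervals.

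We show that {\em if $n=2$ or $3$, then $H$ never has singular continuous spectrum, and its eigenvalues can only accumulate at a closed countable set}. For arbitrary $n$, we show that the only possible obstruction comes from the eigenvalues of the cross-sections at infinity of dimension at least two (Theorem \ref{main}). This settles, among others, the case of polyhedral domains in all dimensions. We do not settle the general case for $n\ge4$ (see Remark \ref{last}).

The analytic scheme is classical: a Mourre estimate \cite{mou} is combined with a complex distortion \cite{ac,bc,hu}, as in \cite{emr}. The difficulty is that the distortion must preserve all the singularities, and there is no explicit candidate for it. We obtain it by duality. If no vector field gives a Mourre estimate, there is a state at infinity which is stationary under all of them. An analogue of Graf's vector field \cite{g} shows that this state is a mixture of bound states of cross-sections. For all but countably many energies $E$, any finite number of one-dimensional bound states gain energy when every point $x$ is given the velocity $Dx$, where $D$ is a suitable derivation of the field $\R$ with $DE=1$. This velocity is not even measurable, but a theorem of Fefferman and Shvartsman \cite{fs} allows us to replace it with a Lipschitz vector field, which contradicts stationarity.

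We first gather the required facts of semialgebraic geometry and construct the distortions. We then build the analogue of Graf's field. The last section contains four analytic lemmas, followed by the main theorem.

We write $B(x,r)$ for the open ball, $\Lip X$ for the Lipschitz constant of a mapping $X$, and $dX$ for its derivative. We fix $q\in(1,p)$ and set $\jv:=1+|V|$. The letters $C$ and $c$ denote positive constants.

\section{Semialgebraic sets}
We refer to \cite{bcr} for semialgebraic geometry and to \cite{afhl} for ultrapowers and Loeb measures.

\begin{dfn}
A subset of $\R^n$ is {\bf semialgebraic} if it is a finite Boolean combination of sets $\{G>0\}$, with $G$ polynomial. A function is semialgebraic if its graph is.
\end{dfn}

Fix a countable real closed field $\Bbbk\subset\R$ over which $\Omega$ and $V$ are defined. A {\bf variety} is a complex algebraic subset of $\CC^n$ defined over $\Bbbk$. Choose a variety $Z\ne\CC^n$ containing $0$ and $\pa\Omega$ such that, off $Z$, the function $V$ is analytic and satisfies a polynomial equation $G(x,V(x))=0$. We require that the leading coefficient of $G(x,\cdot)$, its discriminant, and its values at two fixed rational numbers do not vanish for $x\in\CC^n\setminus Z$. Then $V$ can be continued along every holomorphic disc in $\CC^n\setminus Z$, and the continuation omits two fixed values.

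Let $\Rs$ be the ultrapower of $\R$ along a free ultrafilter on $\mathbb N$. Objects defined by sequences of ordinary objects are called {\bf internal}. We write $\st$ for the standard part of a finite element, and $\approx$ for equality up to an infinitesimal. The standard part of a set consists of the standard parts of its finite points. If $Y$ is a variety, $a\in{}^*\CC^n$, and $0<\rho\in\Rs$, then $\st((Y-a)/\rho)$ is a complex algebraic set of dimension at most $\dim Y$, whose number of components is bounded in terms of $Y$. This is the compactness of the space of projective cycles of given degree.

The ordered field $\Rs$ embeds over $\R$ in a real closed field of Hahn series $\K=\R((t^\Gamma))$ \cite{ka}. A $\mathbb Q$-linear map $\lambda:\Gamma\to\R$ and a $\Bbbk$-derivation $D$ of $\R$ define two $\Bbbk$-derivations of $\K$:
$$\pa_\lambda\sum c_\gamma t^\gamma:=\sum\lambda(\gamma)c_\gamma t^\gamma,\qquad \pa_D\sum c_\gamma t^\gamma:=\sum D(c_\gamma)t^\gamma .$$
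They act coordinatewise on $\K[i]^n$. Writing $\lambda(\rho)$ for the value of $\lambda$ at the leading exponent of $\rho$, we have for $z\neq0$
\begin{equation}\label{der}
\frac{\pa_\lambda z-\lambda(|z|)z}{|z|}\approx0,\qquad \frac{\pa_Dz}{|z|}\ \mbox{ is finite}.
\end{equation}
If $z$ is finite then $\pa_\lambda z\approx0$ and $\pa_Dz\approx D(\st z)$. For either derivation, $\pa a$ is tangent to every variety containing $a$, and $\pa(V(a))=dV(a)\pa a$ for real $a\notin Z$. By the Tarski--Seidenberg principle, a finite system of polynomial equations and inequalities over $\Rs$ which is solvable in $\K$ is solvable in $\Rs$.

We will pass from finite sets to the whole space by means of the following result. A {\bf selection} of a family of sets $\mathcal K(x)$ is a map $\xi$ with $\xi(x)\in\mathcal K(x)$.

\begin{thm}[Fefferman--Shvartsman]\label{fs}
There are $N_0$ and $C$, depending only on $n$, with the following property. Let $\mathcal K(x)\subset\CC^n$ be closed convex sets indexed by a pseudometric space, one of which is a point. If every set of at most $N_0$ indices has a $\kappa$-Lipschitz selection, then the whole family has a $C\kappa$-Lipschitz selection.
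\end{thm}
This is \cite[Theorem 1.2]{fs} when the sets are compact. If $\mathcal K(x_0)=\{v\}$, we reduce to that case by intersecting $\mathcal K(x)$ with the closed ball of center $v$ and radius $\kappa\dist(x,x_0)$, and increasing $N_0$ by one.

The next theorem is a global form of Mostowski's Lipschitz stratification \cite{mo,pa}; valuations were used for such questions in \cite{hy}. We give a proof since we need complex strata that are defined over $\Bbbk$ and controlled at infinity.

\begin{thm}\label{strat}
There are varieties $\CC^n=Z^n\supset Z^{n-1}\supset\dots\supset Z^0\ni0$, with $Z^{n-1}\supset Z$, having the following properties. Set $Z^{-1}:=\emptyset$ and $d_j:=\dist(\cdot,Z^j)$.
\begin{enumerate}[(i)]
\item Each stratum $S_j:=Z^j\setminus Z^{j-1}$ is empty or a complex manifold of dimension $j$, and $\Omega$ is a union of connected components of the sets $S_j\cap\R^n$.
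\item Let $T_a$ be the tangent space at $a$ to the stratum containing $a$, and call a Lipschitz vector field $X$ on $\CC^n$ {\bf stratified} if $X(a)\in T_a$ for all $a$. Given $j\ge1$, $a\in S_j$, and $v\in T_a$, there is a stratified field with $X(a)=v$ and $\Lip X\le C|v|/d_{j-1}(a)$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that $Z^n,\dots,Z^j$ are chosen. Take varieties $Y_1\subset Y_2\subset\dots\subset Z^j$ of dimension less than $j$, such that every such subvariety of $Z^j$ lies in some $Y_k$. We may assume that $Y_1$ contains $0$, the points at which $Z^j$ is not a manifold of dimension $j$, the boundary of $\Omega\cap Z^j$ in $Z^j\cap\R^n$, and $Z$ if $j=n$. We claim that $Z^{j-1}:=Y_k$ works for some $k$. By Theorem \ref{fs} and a cutoff, it suffices to check the following. For $a\in Z^j\setminus Y_k$, $\rho:=\dist(a,Y_k)/k$, and a unit vector $v\in T_a$, every set $A\ni a$ of at most $N_0+1$ points of $B(a,\rho)$ carries a tangent field $\xi$ with $\xi(a)=v$ and $\Lip\xi\le1/\rho$.

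If this fails for all $k$, we get a counterexample $(a,\rho,v,A)$ in the ultrapower such that $\dist(a,Y)/\rho$ is infinite for each variety $Y\subset Z^j$ of dimension less than $j$. Choose a rational linear map $\pi:\CC^n\to\CC^j$ which is finite on $Z^j$ and on $\st((Z^j-a)/\rho)$. For each real $r>0$ there is then a real $r'$ such that $\pi$ maps $\{z\in(Z^j-a)/\rho:|\pi z|<r,\,|z|<r'\}$ properly to $B(0,r)$. This map is onto, its source having pure dimension $j$. Hence no nonzero polynomial over $\Bbbk$ vanishes within a finite multiple of $\rho$ from $\theta:=\pi a$. In particular, $a$ is a generic point over $\Bbbk$ of a component of $Z^j$, and $\pi$ is injective on $T_a$.

{\em Claim.} Let $F\subset{}^*\CC$ be a finitely generated extension of $\Bbbk(\theta)$ and let $\mathcal F\subset F\setminus\{0\}$ be finite. There is a $\Bbbk$-algebra homomorphism $f\mapsto f(\cdot)$ from $\Bbbk[\theta,\mathcal F]$ to the internal holomorphic functions on the unit disc, such that $f(0)=f$, $\theta(s)=\theta+s\rho\pi v$, and $f(s)/f\approx1$ for $f\in\mathcal F$.

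For $F=\Bbbk(\theta)$, this holds because the zeros of $s\mapsto f(\theta+s\rho\pi v)$ are infinite for all nonzero $f\in\Bbbk[\theta]$. By induction on the transcendence degree, two steps remain.

Let $F=F_0(y)$ be algebraic over $F_0$. We apply the claim for $F_0$ to a finite set containing the discriminant of $y$, the nonzero coefficients of the minimal polynomials of $y$ and of the $f\in\mathcal F$, and those of the expressions of the $f$ as polynomials in $y$. The root $y$ continues holomorphically, which extends the homomorphism. If $\sum c_lf^l=0$ is the minimal equation of $f$, then $z=f(s)/f$ satisfies $\sum c_l(s)f^lz^l=0$. After division by $\max|c_lf^l|$, the standard part of this polynomial is nonzero and independent of $s$. By continuity, $z\approx1$.

Let $F=F_0(y)$ be transcendental over $F_0$. After a finite extension of $F_0$, we may assume that $\mathcal F$ consists of elements of $F_0$ and of elements $y-c_l$, $c_l\in F_0$, with $c_1$ nearest to $y$. We apply the claim for $F_0$, including the nonzero differences $c_l-c_1$, and set $y(s):=y+c_1(s)-c_1$. Since $|c_l-c_1|\le2|y-c_l|$, the claim follows.

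Apply it to the nonzero coordinates of the points of $A$ and of their differences. For $b\in A$, the curve $b(s)$ stays in every variety containing $b$, so that $\xi(b):=b'(0)/\rho\in T_b$. Cauchy's inequality gives $\Lip\xi\le1/\rho$, and $\pi\xi(a)=\pi v$ gives $\xi(a)=v$. This is a contradiction.
\end{proof}

The flow of a stratified field preserves the strata. We call $X$ {\bf real} if $X(\bar z)=\overline{X(z)}$. The {\bf real part} $\frac12(X(z)+\overline{X(\bar z)})$ of a stratified field is real and stratified. Let $P_a$ be the orthogonal projection onto $T_a$ and let $P_a^\perp:=I-P_a$. For each $x$, we choose semialgebraically a point $x_i\in Z^i$ nearest to $x$, and call $x_0,\dots,x_n=x$ the {\bf chain} of $x$.

\begin{lem}\label{cons}
\begin{enumerate}[(i)]
\item For $a\in S_j$, $j\ge1$, and $b\in\CC^n$, we have $\|P_b^\perp P_a\|\le C|a-b|/d_{j-1}(a)$. If $b\in S_j$, the same bound holds for $\|P_a-P_b\|$. The stratum $S_j$ contains the graph through $a$ of a $1$-Lipschitz holomorphic map over a ball of $T_a$ of radius $c\,d_{j-1}(a)$, which we call the {\bf sheet} of $a$.
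\item A Lipschitz field $X$ on $Z^j$, tangent to the strata, extends to a stratified field with constant $C\Lip X$. The extension is linear and, on sets of fields with bounded Lipschitz constants, continuous for locally uniform convergence.
\item Let $x\in S_n$, $j\geq1$, $v_i\in T_{x_i}$ for $i<j$, and $v_j\in\CC^n$, with $|v_{i+1}-v_i|\le\kappa d_i(x)$. There is a stratified field $W$ with $\Lip W\le C\kappa$ and $|v_j-W(x_j)|\le C\kappa d_{j-1}(x)$. If $d_j(x)\le d_{j-1}(x)/2$, we can also require $v_j-W(x_j)=P_{x_j}^\perp v_j$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), evaluate at $b$ the fields of Theorem \ref{strat}. The resulting bound allows us to continue the local graph along rays.

We prove (ii) by induction on $j$. Subtracting an extension of $X_{|Z^{j-1}}$, we may assume that $X$ vanishes on $Z^{j-1}$ and that $\Lip X\le1$. Cover $\CC^n\setminus Z^{j-1}$ by Whitney balls $B$ of radius comparable to $c\,d_{j-1}$. If $a\in B\cap S_j$, extend an orthonormal basis of $T_a$ to stratified fields $e_l$ by Theorem \ref{strat}. They are uniformly independent on $B$, so that $X=\sum f_le_l$ on $B\cap S_j$, with $|f_l|\le Cd_{j-1}$ and $\Lip f_l\le C$. Extend the $f_l$ by Whitney's linear operator, take the zero field on the other balls, and glue with a Whitney partition of unity.

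In (iii), the last assertion follows from the first one by Theorem \ref{strat}. For $j=1$, take $W=0$. For $j>1$, induction provides $W$ with $|v_{j-1}-W(x_{j-1})|\le C\kappa d_{j-1}(x)$, since either this difference can be made zero or $d_{j-2}(x)\le2d_{j-1}(x)$. As $|x_j-x_{j-1}|\le2d_{j-1}(x)$, this field works.
\end{proof}

We now integrate stratified fields in complex time. Trivializations that are analytic in the parameter, without Lipschitz bounds, were constructed in \cite{pp}.

\begin{lem}\label{motion}
Let $X$ be a real stratified field with $\Lip X\le1$. There are homeomorphisms $F_s$ of $\CC^n$, $s\in\CC$, $|s|<c$, holomorphic in $s$ and preserving the strata, such that
$$F_0=Id,\qquad \pa_sF_{s|s=0}=X,\qquad\Lip(F_s-Id)\le C|s|.$$
For real $s$, they preserve $\R^n$ and $\Omega$. For $x\in S_n\cap\R^n$, the function $s\mapsto V(F_s(x))$ extends holomorphically to $|s|<c$, with modulus at most $C\langle V(x)\rangle^q$. The constants do not depend on $X$.
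\end{lem}
\begin{proof}
We define $F_s$ on $Z^j$ by induction, starting with the identity of $Z^0$ and decreasing $c$ at each step. Extend $F_s-Id-sX$ from $Z^{j-1}$ to $\CC^n$ by Whitney's linear operator, symmetrized so as to commute with conjugation, and add $Id+sX$. This gives an extension $G_s$ of $F_s$, holomorphic in $s$, with $\pa_sG_{s|s=0}=X$ and $\Lip(G_s-Id)\le C|s|$. It may fail to preserve $S_j$.

By Cauchy's inequality, $(\pa_sF_s)\circ F_s^{-1}$ is a $C$-Lipschitz tangent field on $Z^{j-1}$. Extending it by Lemma \ref{cons} (ii) and integrating along each ray of the $s$-disc, we get a second extension $\Phi_s$. It preserves the strata, is continuous along rays, and satisfies $\Lip(\Phi_s-Id)\le C|s|$. In particular, $T_{\Phi_s(x)}$ is $C|s|$-close to $T_x$.

For $x\in S_j$, let $F_s(x):=z(1)$, where $z$ solves on $S_j$ the equation
$$\dot z=(P_{x|T_z})^{-1}P_x\big(G_s(x)-\Phi_s(x)\big),\qquad z(0)=\Phi_s(x).$$
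The map $G_s-\Phi_s$ is $C|s|$-Lipschitz and vanishes on $Z^{j-1}$. By Lemma \ref{cons} (i), the right-hand side is therefore bounded by $C|s|d_{j-1}(x)$, and it is $C|s|$-Lipschitz in $(x,z)$ as long as these points vary by at most $c\,d_{j-1}(x)$. Hence $z(1)$ exists, $|F_s-\Phi_s|\le C|s|d_{j-1}$, and Gronwall's lemma shows that $F_s-\Phi_s$ is $C|s|$-Lipschitz on $Z^j$.

The point $F_s(x)$ is a nondegenerate solution $z\in S_j$ of the holomorphic equation $P_x(z-G_s(x))=0$, and it is continuous along rays. It is thus the analytic continuation of the solution germ at $s=0$. This gives holomorphy, the derivative at $0$, and the symmetry under conjugation. Being injective and proper, $F_s$ maps each component of $S_j$ onto itself, which ends the induction. For real $s$, it likewise preserves the components of the sets $S_j\cap\R^n$, hence $\Omega$.

Finally, a holomorphic function $f$ on the unit disc that omits two given values satisfies $\log|f(s)|\le\frac{1+|s|}{1-|s|}(C+\log^+|f(0)|)$ (Schottky's theorem, see \cite{ah}). This yields the last bound after decreasing $c$.
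\end{proof}

Cauchy's inequality, applied to the real parts of $X$ and $iX$, now gives for every stratified field
\begin{equation}\label{dv}
|dV\cdot X|\le C\Lip X\,\jv^q\quad\mbox{on }S_n\cap\R^n.
\end{equation}

\begin{exa}
A Lipschitz field tangent to the boundary of the horn $\{x>1,\ |y|<x^a\}$, $a<1$, cannot be the Euler field. The natural substitute is $x\pa_x+ay\pa_y$. It expands the width of the horn when this width tends to infinity, and preserves it when it is constant. The next section produces such a behavior at all points and scales simultaneously.
\end{exa}

\section{Expanding vector fields}
In this section, $\ep\in(0,1)$ and $\Lambda,\tau,R\geq2$ are parameters. The constants $C$, $c$, and those implied by $O(\cdot)$ do not depend on them.

\begin{dfn}
A {\bf profile} is a function $\alpha:(0,\infty)\to[-\Lambda,\Lambda]$ which is $\frac1\tau$-Lipschitz in $\log\rho$, with $\alpha=0$ on $[\frac1\tau,\tau]$, $\alpha\ge0$ on $[1,\infty)$, and $\alpha\ge1$ on $[R,\infty)$. It is {\bf realized} on a finite set $A\subset\CC^n$ by vectors $\xi(a)\in T_a$ if
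$$|\xi(a)-\xi(b)-\alpha(|a-b|)(a-b)|\le\ep|a-b|$$
for distinct $a,b\in A$, and $|dV(a)\xi(a)|\le\ep\langle V(a)\rangle^q$ for $a\in A\cap S_n\cap\R^n$.
\end{dfn}

\begin{lem}\label{finite}
Given $N$ and $\ep$, there is $\Lambda$ such that, for every $\tau$ and all sufficiently large $R$, some profile is realized on each set of at most $N$ points.
\end{lem}
\begin{proof}
Otherwise, there is a counterexample $A$ in the ultrapower, with $\Lambda$ and $\tau$ infinite and $\log R\ge\tau^2$. Call $\rho$ and $\rho'$ equivalent if $\log(\rho/\rho')/\tau$ is finite. The classes form an ordered $\mathbb Q$-vector space, and the class of $\rho$ only depends on its leading exponent. Consider the numbers $1/\tau,\tau,R$, and the nonzero distances in $A$. By Farkas' lemma, there is a $\mathbb Q$-linear form $\lambda$, constant on classes, such that $\lambda(\rho)\ge1$ for those of these numbers whose class is larger than that of $1$.

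Set $\alpha:=\lambda$ at all these numbers, interpolate linearly in $\log\rho$, and extend by constants. Since $\lambda$ is real-valued, $\alpha$ is a profile. By (\ref{der}), the vectors $\xi(a):=\pa_\lambda a$ realize it over $\K$. Indeed, $\pa_\lambda(V(a))$ is infinitesimal if $V(a)$ is finite, and is a finite multiple of $V(a)$ otherwise. Hence $\alpha$ is realized over $\Rs$, a contradiction.
\end{proof}

The profile depends on $A$. We next choose the rates of expansion coherently.

\begin{lem}\label{select}
Given $\ep$, there is $\Lambda$ such that, for $\tau$ and then $R$ large enough, there are functions $\alpha_j:S_n\to[-\Lambda,\Lambda]$, $0\le j<n$, satisfying
\begin{equation}\label{slow}
|\alpha_j(x)-\alpha_j(y)|\le C\ep\log\Big(1+\frac{|x-y|}{\min(d_j(x),d_j(y))}\Big)
\end{equation}
and having the following property. For all $x\in S_n$ and $b\in\CC^n$, a profile $\alpha$ with $\alpha(d_j(x))=\alpha_j(x)+O(\ep)$ for all $j<n$ is realized on $\{x_0,\dots,x_n,b\}$.
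\end{lem}
\begin{proof}
Let $\delta_j(x,y)$ be the hyperbolic distance between $(x,d_j(x))$ and $(y,d_j(y))$ in the half-space $\CC^n\times(0,\infty)$. It is comparable to the logarithm in (\ref{slow}), so that $\delta_i\le C\delta_j$ for $i\le j$. For every $\kappa>0$, the half-space has a partition of unity with uniformly bounded supports and $\sum|\nabla\varphi|\le\kappa$, in the hyperbolic metric. To see this, take one with $\sum|\nabla\varphi|\le C$ and average $\varphi(x,e^s\rho)$ over $s\in[0,C'/\kappa]$. Choose such partitions successively for $j=n-1,\dots,0$, with constants $\kappa_j$ and supports of diameter at most $r_j$, in such a way that $\Lambda\kappa_j\le\ep$ and $C\Lambda\kappa_jr_l\le\ep$ for $l>j$. Here $\Lambda$ is given by Lemma \ref{finite}, for an $N$ depending only on $n$ that is specified below. Take $\tau\ge C\max r_j/\ep$.

The profiles realized on $\{x_0,\dots,x_n,b\}$ form a convex set $\mathcal A_{x,b}$, compact for locally uniform convergence. Given a set $\mathcal B$ of profiles, let $[\mathcal B]_{x,j}$ be the set of profiles that agree at $d_0(x),\dots,d_j(x)$ with some element of $\mathcal B$. Define
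$$\mathcal B_n(x):=\bigcap_b[\mathcal A_{x,b}]_{x,n-1},\qquad\mathcal B_j(x):=\bigcap_{\delta_j(x,y)\le r_j}[\mathcal B_{j+1}(y)]_{x,j}.$$
If any $mn+1$ sets of one level have a common element, then so do any $m$ sets of the next level. This follows from Helly's theorem in $\R^{mn}$, after evaluating the profiles at the numbers $d_i(x)$ attached to the $m$ given points. Hence all the $\mathcal B_0(x)$ are nonempty if $N$ is large enough.

Suppose that $\alpha_0,\dots,\alpha_{j-1}$ are defined and that, for each $x$, we have $\beta^x\in\mathcal B_j(x)$ with $|\beta^x(d_i(x))-\alpha_i(x)|\le2j\ep$ for $i<j$. Pull back the $j$-th partition by $y\mapsto(y,d_j(y))$. For each nonzero member $\varphi$, pick $x_\varphi\in S_n$ at which it is positive, and set
$$\alpha_j(y):=\sum_\varphi\varphi(y)\,\beta^{x_\varphi}(d_j(x_\varphi)).$$
This function is $\Lambda\kappa_j$-Lipschitz for $\delta_j$. If $\varphi(y)>0$, some $\beta^{\varphi,y}\in\mathcal B_{j+1}(y)$ agrees with $\beta^{x_\varphi}$ at $d_i(x_\varphi)$ for $i\le j$. Put $\beta^y:=\sum\varphi(y)\beta^{\varphi,y}\in\mathcal B_{j+1}(y)$. Passing from $x_\varphi$ to $y$ changes $\alpha_i$, $i<j$, by at most $\ep$, and changes the value of any profile at $d_i$, $i\le j$, by at most $\ep$. The new $\beta^y$ thus satisfy the hypothesis for $j+1$. For $j=n$, this hypothesis is the desired property.
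\end{proof}

The following field plays the role of the one of Graf \cite{g}, which corresponds to a finite union of linear subspaces. We write $P_j(x):=P_{x_j}$.

\begin{pro}\label{graf}
Given $\ep$, there is $\Lambda$ such that, for $\tau$ and then $R$ large enough, there are a real stratified field $X$ and a function $h$ on $\R^n$ with $\Lip X+|h|\le C\Lambda$ and $\Lip h\le C\ep$, which satisfy, at almost every $x\in\R^n$ such that $d_{n-1}(x)\ge1/\tau$:
\begin{enumerate}[(i)]
\item $|\dv X-h|\le C\ep$ and $|dV\cdot X|\le C\ep\jv^q$;
\item $\langle dX\,v,v\rangle\ge-C\ep|v|^2$ for all $v\in\R^n$;
\item $\langle dX\,v,v\rangle\ge|P_j(x)v|^2-C\ep|v|^2$ if $1\le j\le n$ and $d_{j-1}(x)\ge R(1+d_j(x))$.
\end{enumerate}
\end{pro}
\begin{proof}
With the functions of Lemma \ref{select}, define on $S_n$
$$c_l:=\alpha_{l-1}-\alpha_l,\qquad A_j:=\alpha_jI+\sum_{l=1}^jc_lP_l=A_{j-1}-c_jP_j^\perp .$$
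Comparison with a profile shows that $|c_l|\le C\ep+\frac1\tau\log(d_{l-1}/d_l)$, so that $c_ld_l/d_{l-1}=O(\ep)$. Lemma \ref{cons} (i) then gives
\begin{equation}\label{star}
c_l(x)P_l(x)P_b^\perp=O(\ep)\quad\mbox{if }|b-x|\le Cd_l(x).
\end{equation}
In the same way, using (\ref{slow}), we get
$$A_j(y)-A_j(x)=O\Big(\ep+\ep\log^+\frac{d_j(x)}{d_j(y)}\Big)\quad\mbox{if }|y-x|\le Cd_j(x).$$
Every power of this logarithm has bounded mean on the ball in question, by the estimate of the volume of tubes around algebraic sets \cite{w}. By Morrey's inequality, a Lipschitz field $X_j$ such that $dX_j=A_j+O(\ep)$ almost everywhere therefore satisfies
\begin{equation}\label{morrey}
X_j(y)-X_j(y')=A_j(x)(y-y')+O(\ep d_j(x)),\qquad y,y'\in B(x,Cd_j(x)).
\end{equation}

We construct such fields $X_0,\dots,X_{n-1}$ on $\CC^n$, with $X_j$ tangent to the strata along $Z^j$ and $X_j-X_{j-1}=O(\ep d_{j-1})$ on $Z^j$. Set $X_0:=\alpha_0\Theta$, where $\Theta$ is a fixed smooth field equal to $x-a$ near each $a\in Z^0$ and to $x$ near infinity. For $\tau$ large, $\alpha_0=O(\ep)$ wherever $d\Theta\ne I$, so that $dX_0=A_0+O(\ep)$. Assume now that $X_{j-1}$ is constructed, and denote by $\nu(a):=P_a^\perp X_{j-1}(a)$, $a\in Z^j$, its normal component. It vanishes on $Z^{j-1}$.

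{\em Step 1: the size of $\nu$.} Let $x\in S_n$ and $b\in\CC^n$, and let $\xi$ realize the profile given by Lemma \ref{select}. For $i<j$, we have $X_{j-1}=X_i+O(\ep d_i(x))$ at $x_i$ and $x_{i+1}$. Since $x-x_i\perp T_{x_i}$ and $x-x_{i+1}\perp T_{x_{i+1}}$, it follows from (\ref{star}) and (\ref{morrey}) that
$$X_{j-1}(x_{i+1})-X_{j-1}(x_i)=\alpha_i(x)(x_{i+1}-x_i)+O(\ep d_i(x)).$$
The same holds for $\xi$, because $\rho|\alpha(\rho)-\alpha(d_i)|=O(\ep d_i)$ for $\rho\le Cd_i$. We apply Lemma \ref{cons} (iii) to $X_{j-1}-\xi$. If $d_j(x)\le d_{j-1}(x)/2$, it provides a stratified field $W$ with $\Lip W=O(\ep)$ and
\begin{equation}\label{w}
(X_{j-1}-\xi-W)(x_j)=\nu(x_j)=O(\ep d_{j-1}(x)).
\end{equation}
This step is also valid for $j=n$, with $\nu=0$. For $j<n$, letting $x$ tend to a point of $S_j$, we see that $\nu=O(\ep d_{j-1})$ on $Z^j$.

{\em Step 2: $\nu$ is $O(\ep)$-Lipschitz on the inner half of each sheet.} Let $a\in S_j$ and $r:=d_{j-1}(a)$. On $B(a,r/2)$, the field $X_{j-1}$ is the sum of a complex affine map $M$ and of an $O(\ep)$-Lipschitz map vanishing at $a$. As $y\mapsto P_y$ is $O(1/r)$-Lipschitz on the sheet, it suffices to treat $P_y^\perp M(y)$, which is $O(\ep r)$. If the sheet is the graph of $g$, then $P_y^\perp M(y)=P_y^\perp f(y)$, where $f:=P_a^\perp M-dg\,P_aM$ is holomorphic and $O(\ep r)$. We conclude by Cauchy's inequality.

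{\em Step 3: comparison of different sheets.} Let $x\in S_n$, $a:=x_j$, $\rho:=d_j(x)$, and $r:=d_{j-1}(x)$. We claim that
\begin{equation}\label{two}
\nu(b)=\nu(a)+c_j(x)P_a^\perp(b-a)+O(\ep\rho),\qquad b\in Z^j\cap B(x,C\rho).
\end{equation}
If $\rho\ge cr$, all the terms are $O(\ep\rho)$. Otherwise, the sheet of $b$ meets $a+T_a^\perp$ at a point $b'$ such that $b'-b=O(\rho)$ and $P_a^\perp(b'-b)=O(\rho^2/r)$. By Step 2, we may therefore assume that $b-a\perp T_a$. By (\ref{star}), the increment of $X_{j-1}$ from $a$ to $b$ is then $\alpha_{j-1}(x)(b-a)+O(\ep\rho)$, while that of $\xi$ is $\alpha_j(x)(b-a)+O(\ep\rho)$. Hence (\ref{w}) gives
$$(X_{j-1}-\xi-W)(b)=\nu(a)+c_j(x)(b-a)+O(\ep\rho).$$
Applying $P_b^\perp=P_a^\perp+O(\rho/r)$, we obtain (\ref{two}).

{\em Step 4: extension.} Take a Whitney partition of unity of $\CC^n\setminus Z^j$, with centers $x\in S_n$, and use it to glue the affine maps $y\mapsto\nu(x_j)+c_j(x)P_j(x)^\perp(y-x_j)$. By (\ref{two}), the maps attached to overlapping balls differ there by $O(\ep d_j)$, and their linear parts differ by $O(\ep)$. We get a continuous extension $\tilde\nu$ of $\nu$ with $d\tilde\nu=c_jP_j^\perp+O(\ep)$ almost everywhere. The field $X_j:=X_{j-1}-\tilde\nu$ completes the induction.

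Let $X$ be the real part of $X_{n-1}$. Near each $x\in S_n$, the map $X_{n-1}-A_{n-1}(x)$ is $O(\ep)$-Lipschitz, so that $dX=\re A_{n-1}+O(\ep)$ almost everywhere on $\R^n$. The bound on $dV\cdot X$ follows from (\ref{dv}) and from (\ref{w}) for $j=n$. Either $P_l$ has rank $l$ or $c_l=O(\ep)$, so that the trace of $A_{n-1}$ is $\sum\alpha_i+O(\ep)$. As $\alpha_i=O(\ep)$ when $1/\tau\le d_i\le\tau$, we can take $h:=\sum\chi(d_i)\alpha_i$, where $\chi$ is smooth, zero on $[0,1]$, and equal to $1$ on $[2,\infty)$.

Finally, let $l_1<\dots<l_m=n$ be the indices for which $d_l(x)\le(\ep/\Lambda)d_{l-1}(x)$. For $\tau$ large, $c_l=O(\ep)$ for the other ones. With $P_{l_0}:=0$, we thus have
$$A_{n-1}=\sum_{i=1}^m\alpha_{l_i-1}(P_{l_i}-P_{l_{i-1}})+O(\ep).$$
By Lemma \ref{cons} (i), the $P_{l_i}$ are $O(\ep/\Lambda)$-close to an increasing family of orthogonal projections. If $d_{n-1}(x)\ge1/\tau$, all the $\alpha_i$ are at least $-C\ep$, which gives (ii). In (iii), if $R\ge\Lambda/\ep$, then $j$ is one of the $l_i$, and $\alpha_i\ge1-C\ep$ for $i<j$.
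\end{proof}

\section{Singular continuous spectrum}
\begin{dfn}
A pair $(\Omega',V')$ is a {\bf limit} of $(\Omega,V)$ if, along some sequence of points $x$ tending to infinity, $\dist(x+\cdot,\R^n\setminus\Omega)$ converges to $\dist(\cdot,\R^n\setminus\Omega')$ and $V(x+\cdot)$ converges to $V'$ almost everywhere. If this pair is invariant under the translations of a subspace $L\ne0$, its restriction to $L^\perp$ is a {\bf cross-section}, of dimension $n-\dim L$. We denote by $\mathcal E$ the set of all the eigenvalues of the Dirichlet operators $-\Delta+V'$ of the cross-sections of dimension at least $2$.
\end{dfn}

Condition (\ref{hyp}) passes to limits and cross-sections by Fatou's lemma. It is important that cross-sections of dimension $0$ and $1$ are left out. For the layer $\{|z|<1+x^2/(1+x^2+y^2)\}$, they include intervals of every length in $[2,4]$, whose eigenvalues fill a half-line.

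Fix $E\in\R$. Until the main theorem, functions are real-valued, and elements of $H^1_0(\Omega)$ are extended by zero. Given $u$ and a real stratified field $X$, set
\begin{gather*}
m:=|\nabla u|^2+\jv^qu^2,\qquad\ell:=|\nabla u|^2+(V-E)u^2,\\
e_X:=-2\langle dX\,\nabla u,\nabla u\rangle+(dV\cdot X)u^2+\ell\dv X,\qquad\delta_X(u):=\int e_X .
\end{gather*}
Thus $\delta_X$ is the variation of the quadratic form of $H-E$ along $X$. By (\ref{dv}), we have $|e_X|\le C\Lip X\cdot m$.

The {\bf class} of a point $x\in\Rs^n$ is the least $j$ such that $d_j(x)$ is finite. We put $Z^i_x:=\st(Z^i-x)$ and $V_x:=\st V(x+\cdot)$, and let $\Omega_x$ be the complement of $\st((\R^n\setminus\Omega)-x)$. Since the continuations of $V$ omit two values and the integrals of $|V|$ over unit balls are bounded, Montel's theorem shows that $V(x+\cdot)$ and its derivatives converge locally uniformly off $Z_x^{n-1}$, along the ultrafilter. The function $V_x$ is analytic there and satisfies a nontrivial polynomial equation, the normalized limit of the translates of $G$. If $x$ is infinite, $(\Omega_x,V_x)$ is a limit of $(\Omega,V)$.

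\begin{lem}\label{limit}
\begin{enumerate}[(i)]
\item If $x$ has class $j\ge1$, there is a subspace $L\subset\R^n$ of dimension $j$ such that $\st T_a=L\otimes\CC$ for all $a\in Z^j$ at finite distance from $x$. The sets $\Omega_x$, $Z_x^i$ and the function $V_x$ are invariant under $L$.
\item Let $u$ be an internal element of $H_0^1(\Omega)$ with $(H-E)u=g_0+\dv g$ in $\Omega$. Assume that, on all finite balls about $x$, the $H^1$ norm of $u$ is finite and the $L^2$ norms of $g_0,g$ are infinitesimal. Then $u(x+\cdot)$ converges in $H^1_{loc}$ to a solution $u_x$ of $(-\Delta+V_x-E)u_x=0$ in $\Omega_x$, with $\chi u_x\in H_0^1(\Omega_x)$ for all $\chi\in\mathcal C_c^\infty(\R^n)$. Moreover, $(\jv^{q/2}u)(x+\cdot)$ converges in $L^2_{loc}$ to $\langle V_x\rangle^{q/2}u_x$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{cons} (i), $\st T_a$ does not depend on $a$. Comparing $a$ with $\bar a$, we see that it is real. For $v\in L$, Theorem \ref{strat} gives a real stratified field with infinitesimal Lipschitz constant and $X(x)\approx v$. Its flow and (\ref{dv}) prove (i).

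In (ii), let $u_x$ be the weak limit. The convergence is strong in $L^2_{loc}$, and (\ref{hyp}) bounds the integral of $\jv^qu^2$ over $\{|V|>M\}$ in a finite ball by a constant times $M^{q-p}$. This gives the last assertion and the equation.

Let $B$ be a ball whose closure avoids $Z_x^{n-2}$. Each point $a\in\pa\Omega$ near $x+B$ lies in $S_{n-1}$, and the real points of its sheet form a Lipschitz disc disjoint from $\Omega$, with radius bounded below. For small real $r$, the Poincar\'e inequality gives $\int_{B(a,r)}u^2\le Cr^2\int_{B(a,r)}|\nabla u|^2$. Summing and passing to the limit, we find that the integral of $u_x^2$ over $B\cap\{\dist(\cdot,\R^n\setminus\Omega_x)<r\}$ is $O(r^2)$. If $\chi$ is supported in $B$, the functions obtained by cutting off $\chi u_x$ at distance $r$ from $\R^n\setminus\Omega_x$ are thus bounded in $H^1$, so that $\chi u_x\in H^1_0(\Omega_x)$. This extends to every $\chi$, since $Z_x^{n-2}\cap\R^n$ has dimension at most $n-2$, hence zero capacity. Testing the two equations with $\chi^2u$ and $\chi^2u_x$ now shows that $\int\chi^2|\nabla u|^2$ converges, which gives strong convergence.
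\end{proof}

We turn to dimension one. A {\bf zero mode} is a solution $\psi\in H_0^1(I)$ of $\psi''=U\psi$, where $I\subset\R$ is open and semialgebraic and $U$ is semialgebraic and uniformly locally integrable on $\R$. Let $\Sigma\supset\pa I$ be a finite set off which $U$ is analytic. Given a $\Bbbk$-derivation $D$ of $\R$, put $U^D(w):=D(U(w))-U'(w)Dw$, and
\begin{equation}\label{j}
J_D(\psi):=\int_I(U\psi^2-\psi'^2)\eta'+(U^D+U'\eta)\psi^2,
\end{equation}
where $\eta$ is any Lipschitz function such that $\eta(w)=Dw$ for $w\in\Sigma$. The proof below shows that $U^D$ is the derivative of $U$ with respect to its coefficients, and that the integral converges for one choice of $\eta$.

The choice of $\eta$ is irrelevant. Indeed, adding a function $\zeta$ that vanishes on $\Sigma$ adds $(\zeta(U\psi^2-\psi'^2))'$ to the integrand. This term is integrable since $|U'\zeta|\le C(1+|U|)$. As $U\psi^2-\psi'^2\in L^1$, the boundary terms at $\Sigma$ and at infinity vanish along suitable sequences. In particular, $J_0=0$.

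\begin{lem}\label{sard}
There is a countable set $\mathcal N$ such that, given $E\notin\mathcal N$ and finitely many zero modes, there is a $\Bbbk$-derivation $D$ of $\R$ with $DE=1$ and $J_D(\psi)=0$ for each of them.
\end{lem}
\begin{proof}
We may assume that each $I$ is an interval and $\psi\ne0$. Then $U>0$ near the infinite ends of $I$. Indeed, suppose that $U\le0$ near $+\infty$. If $|U|$ is nondecreasing, so is $\psi'^2+|U|\psi^2$, which cannot be integrable. Otherwise $\psi^2+\psi'^2/|U|$ is nondecreasing. Since $\psi\to0$, the function $\psi$ then has no large critical point, and $\pm\psi$ is eventually positive, decreasing, and concave, which is absurd.

Choose a tuple of reals $\theta$, with $\theta_1=E$, such that all our data are the members at $\theta$ of semialgebraic families $(I_{\theta'},U_{\theta'})$ defined over $\Bbbk$. Let $\Theta\ni\theta$ be a Nash manifold over $\Bbbk$ of least dimension. Every semialgebraic subset of $\Theta$ defined over $\Bbbk$ and containing $\theta$ is then a neighborhood of $\theta$, and the tangent vectors at $\theta$ are exactly the vectors $D\theta$. There are countably many possibilities for $\Theta$ and the families.

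Consider one of the modes. Enlarge $\Sigma$ so that it contains the isolated zeros of $U$ and the points at which the family is not analytic. The points $w_l$ of $\Sigma$ are the values at $\theta$ of Nash functions $w_l(\theta')$ over $\Bbbk$. Set $\varphi_{\theta'}(w):=w+\sum(w_l(\theta')-w_l)\chi_l(w)$, where the $\chi_l$ are smooth, have disjoint compact supports, and equal $1$ near $w_l$. By Puiseux's theorem with parameters \cite{paw}, on each side of $w_l(\theta')$ and at $\pm\infty$, the function $U_{\theta'}$ is either zero or a fixed power of $|w-w_l(\theta')|$, resp. $|w|$, times a unit which is analytic in $\theta'$ and in a root of the local coordinate. Hence $U_{\theta'}\circ\varphi_{\theta'}=U\cdot g_{\theta'}$, where $\theta'\mapsto g_{\theta'}\in L^\infty$ is analytic near $\theta$. The pulled-back forms
$$b_{\theta'}(f):=\int_I f'^2/\varphi'_{\theta'}+Ug_{\theta'}\varphi'_{\theta'}f^2$$
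are therefore analytic in $\theta'$ on the Hilbert space of the functions that vanish at the finite ends of $I$, with squared norm $\int_If'^2+(|U|+1_{I_0})f^2$. Here $I_0$ is a large compact interval. The derivative of $b_{\theta'}(\psi)$ in the direction $D\theta$ is $J_D(\psi)$.

As $U>0$ on $I\setminus I_0$, the form $b_\theta$ differs from the scalar product by a compact one. The kernel of $b_{\theta'}$ corresponds to the solutions of $f''=U_{\theta'}f$ that vanish at the finite ends and satisfy $\int f'^2+|U_{\theta'}|f^2<\infty$. There is no boundary term at infinity, because test functions are $O(|w|^{1/2})$ and $f'\in L^2$. The kernel of $b_\theta$ is spanned by $\psi$, by uniqueness for the Cauchy problem at a finite end, or by the positivity of $U$ at an infinite one.

Let $M$ be the set of the $\theta'\in\Theta$ for which all our equations have such a nonzero solution. It only depends on the families and, by the Fredholm property, it is a real analytic set near $\theta$. The part of $M$ near which $M$ is analytic is a countable union of analytic manifolds, and on each of them the analytic function $\theta'_1$ has countably many critical values. Let $\mathcal N$ consist of all these values, for all $\Theta$ and all families.

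If $E\notin\mathcal N$, there is an analytic curve $\theta(s)$ in $M$ with $\theta(0)=\theta$ and $\dot\theta_1(0)=1$. Choose $D$ with $D\theta=\dot\theta(0)$. For each mode, there are $\psi_s\in\ker b_{\theta(s)}$ tending to $\psi$, and $(b_{\theta(s)}-b_\theta)(\psi_s,\psi)=0$. Dividing by $s$ and letting $s\to0$ gives $J_D(\psi)=0$.
\end{proof}

We now relate $J_D$ to vector fields. For $K>0$, let $M_K(x,X)$ be the mean value of $\int_Qe_X/\int_Qm$ over all the translates $Q$ of $[0,K]^n$ that contain $x$, with $0/0:=0$. Then $|M_K|\le C\Lip X$ and, by Fubini's theorem,
\begin{equation}\label{mean}
\int M_K(x,X)\,m(x)\,dx=\delta_X(u).
\end{equation}

In the situation of Lemma \ref{limit} (ii), we call $x$ {\bf good} if it has class $n-1$ or $n$ and $u_x$ is invariant under $L$, with restriction $0\ne\psi\in H^1(L^\perp)$. In class $n-1$, $\psi$ is a zero mode for $U=V_x-E$. In class $n$, $\psi$ is a constant, $V_x=E$, and we set $J_D(\psi):=0$.

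\begin{lem}\label{force}
Let $x$ be good and let $D$ be a $\Bbbk$-derivation of $\R$. Suppose that $\pa_Dx=\sum a_lY_l(x)$, where the $a_l\in\K$ are finite and the $Y_l$ are finitely many internal real stratified fields with finite Lipschitz constants. Then $X:=\sum\st(a_l)Y_l$ satisfies
$$\lim_{K\to\infty}\st M_K(x,X)=\frac{J_D(\psi)+DE\int_{L^\perp}\psi^2}{\int_{L^\perp}|\nabla\psi|^2+\langle V_x\rangle^q\psi^2}.$$
\end{lem}
\begin{proof}
Let $X_x:=\st(X(x+\cdot)-X(x))$. For finite $y$ with standard part $y^\circ$, the vector
$$\zeta(y):=\sum a_lY_l(x+y)-\pa_D(x+y)$$
is tangent to the stratum of $x+y$, and its standard part is $X_x(y^\circ)-Dy^\circ$. If $y$ is real and $y^\circ\notin Z_x^{n-1}$, the numbers $dV\cdot Y_l(x+y)$ are finite by (\ref{dv}), whence
\begin{equation}\label{pot}
dV\cdot X(x+y)\approx D(V_x(y^\circ))+dV_x(y^\circ)\st\zeta(y).
\end{equation}
In class $n$, this is $DE$. The other terms of $e_X$ tend to zero, and we are done.

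In class $n-1$, write $y^\circ=t+w\nn$, with $t\in L$ and $\nn$ a unit normal to $L$. Then $Z_x^{n-1}\cap\R^n=L+\Sigma\nn$ with $\Sigma$ finite. Consider the Lipschitz function
$$\eta(t,w):=\nn\cdot X_x(y^\circ)+D\nn\cdot y^\circ=Dw+\nn\cdot\st\zeta(y).$$
If $w\in\Sigma$, we can choose $y$ complex with $x+y\in Z^{n-1}$, and then $\st\zeta(y)\in L\otimes\CC$. Hence $\eta(t,w)=Dw$ for $w\in\Sigma$. Since $D\nn\cdot\nn=0$, we also have $\pa_w\eta=\langle dX_x\nn,\nn\rangle$. The right-hand side of (\ref{pot}) is $DE+U^D+U'\eta$. By Lemma \ref{limit}, $e_X(x+\cdot)$ therefore converges weakly to
$$(U\psi^2-\psi'^2)\pa_w\eta+(U^D+U'\eta+DE)\psi^2+(\psi'^2+U\psi^2)\dv_tX_x^L,$$
where $X_x^L$ is the component of $X_x$ along $L$. This function is dominated by an integrable function of $w$. For each $t$, the first two terms have integral $J_D(\psi)+DE\int\psi^2$, by (\ref{j}). On a convex set of diameter $O(K)$ in $L$, the integrals of $\dv_tX_x^L(t,w)$ and $\dv_tX_x^L(t,0)$ differ by $O(|w|K^{n-2})$, by the divergence theorem. As $\int\psi'^2+U\psi^2=0$, the last term contributes $o(K^{n-1})$. The ratios that define $M_K$ thus converge to the stated value, uniformly over the cubes whose boundary is at distance at least $cK$ from $x$, for each $c>0$. Since all the ratios are bounded, the lemma follows.
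\end{proof}

These lemmas lead to the Mourre estimate. Let $\mathcal X$ be the set of real stratified fields with $\Lip X\le1$.

\begin{lem}\label{mourre}
If $E\notin\mathcal N\cup\mathcal E$, there are $X\in\mathcal X$ and $k\ge1$ such that, for all $u\in H_0^1(\Omega)$,
\begin{equation}\label{mou}
\delta_X(u)+k\|(H-E)u\|_{H^{-1}}^2+k\|u\|_{L^2(B(0,k))}^2\ge\frac1k\|u\|_{H^1}^2 .
\end{equation}
\end{lem}
\begin{proof}
Suppose not.

{\em Step 1: a stationary state.} The set $\mathcal X$ is convex, and compact for locally uniform convergence since stratified fields vanish at $0$. By (\ref{dv}), the linear function $X\mapsto\delta_X(u)$ is continuous on it. For each $k$, compactness and the minimax theorem thus provide finitely many functions $u_i$, with $\sum\|u_i\|_{H^1}^2=1$, such that the sum over $i$ of the left-hand sides of (\ref{mou}) is less than $1/k$ for all $X\in\mathcal X$. We regard $u=(u_i)$ as a single function on a disjoint union of copies of $\R^n$, balls and cubes being taken in the relevant copy, and we pass to the ultrapower in $k$. Using $0$ and $\pm X$, we see that $\|(H-E)u\|_{H^{-1}}$ and $\|u\|_{L^2(B(0,k))}$ are infinitesimal, and that
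\begin{equation}\label{stat}
\delta_X(u)\approx0
\end{equation}
for every internal real stratified field with finite Lipschitz constant. By (\ref{hyp}), we can renormalize so that $\int m=1$. Let $\omega$ be the Loeb probability measure of $m\,dx$.

Denote by $Q(x)$ the unit lattice cube containing $x$. For any internal measurable $\sigma\ge0$ and real $K\ge1$, summation over the cubes gives
\begin{equation}\label{transport}
\int\st\frac{\int_{B(x,K)}\sigma}{\int_{Q(x)}m}\,d\omega(x)\le CK^n\st\int\sigma .
\end{equation}
Write $(H-E)u=g_0+\dv g$, with $g_0$ and $g$ infinitesimal in $L^2$, and take $\sigma=m$ and $\sigma=g_0^2+|g|^2$. We find that, for almost every $x$, Lemma \ref{limit} (ii) applies to $u/(\int_{Q(x)}m)^{1/2}$. The limit $u_x$ is nonzero, by strong convergence. Taking $\sigma=u^21_{B(0,k)}$ then shows that the points of class $0$ form a null set. Strong convergence also shows that the proportion of $\int_{Q(x)}m$ carried by $\{d_{n-1}<1/\tau\}$ tends to zero as $\tau\to\infty$. By dominated convergence, so does $\omega(\{d_{n-1}<1/\tau\})$.

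{\em Step 2: almost every point is good.} Let $X$ and $h$ be given by Proposition \ref{graf}. We have
$$\int h\ell=\langle(H-E)u,hu\rangle-\int u\nabla u\cdot\nabla h=O(\ep).$$
Hence (\ref{stat}) yields, for $1\le j\le n$,
$$\st\int_{\{d_{j-1}\ge R(1+d_j)\}}|P_j\nabla u|^2\le C\ep+C\Lambda\,\omega(\{d_{n-1}<1/\tau\}).$$
Since $\Lambda$ does not depend on $\tau$, the right-hand side can be made arbitrarily small. The domain of integration contains all the finite balls about points of class $j$. By (\ref{transport}), $u_x$ is therefore invariant under $L$ for almost every $x$.

If $x$ has class $j$, the set $Z_x^j$ has dimension at most $j$ and is invariant under $L\otimes\CC$, so that it is a union of boundedly many translates of this space. For real $r$, the set $\{d_j\le r\}$ thus meets at most $C_rK^j$ lattice cubes in $B(x,K)$. Consequently, if we take $\sigma=m$ in (\ref{transport}) and only integrate over an internal set of points of class $j$ with $d_j\le r$, the bound improves to $C_rK^j$. By inner regularity of $\omega$ and Fatou's lemma, $\liminf_KK^{-j}\|u_x\|^2_{H^1(B(0,K))}$ is finite at almost every point of class $j$. The restriction of $u_x$ to $L^\perp$ is then an eigenfunction of a cross-section of dimension $n-j$. As $E\notin\mathcal E$, we have $j\ge n-1$.

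{\em Step 3: the forces.} For $x\in S_n\cap\R^n$, choose measurably $Y_{x,1},\dots,Y_{x,n}$ in a countable dense subset of $\mathcal X$, so that $|\det(Y_{x,l}(x))|$ is at least half of its maximum. Write each vector as $\xi=\sum a_l(x,\xi)Y_{x,l}(x)$. By Cramer's rule, $|a_l(x,Y(x))|\le2\Lip Y$ for every real stratified field $Y$. For $x$ in the ultrapower, the numbers $a_l(x,\pa_Dx)$ are finite. Indeed, Lemma \ref{cons} (iii) bounds $|a_l(x,\re v_n)|$ by $C\kappa$ for all tangent vectors $v_i$ along the chain with $|v_{i+1}-v_i|\le\kappa d_i(x)$. This remains true over $\K$, and applies to $v_i=\pa_Dx_i$ by (\ref{der}).

Along a sequence $K\to\infty$, the bounded functions $x\mapsto\st M_K(x,Y_{x,l})$ converge weakly in $L^2(\omega)$. By Loeb's lifting theorem, the limits are the standard parts of bounded internal functions $f_l$. Set $f_x(\xi):=\sum a_l(x,\xi)f_l(x)$. By Mazur's lemma, convex combinations of the tails of our sequences converge almost everywhere, simultaneously for all $l$. Hence there is a set $\mathcal G$ of good points, of full measure, on which Lemma \ref{force} gives, {\em for every} $D$,
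\begin{equation}\label{fd}
f_x(\pa_Dx)\approx\frac{J_D(\psi)+DE\int\psi^2}{\int|\nabla\psi|^2+\langle V_x\rangle^q\psi^2}.
\end{equation}
If $Y$ is an internal real stratified field with finite Lipschitz constant, then $Y-\sum a_l(x,Y(x))Y_{x,l}$ vanishes at $x$. Applying Lemma \ref{force} to this field with $D=0$, and using (\ref{mean}) and (\ref{stat}), we obtain
\begin{equation}\label{balance}
\int\st f_x(Y(x))\,d\omega(x)=\lim_K\int\st M_K(x,Y)\,d\omega(x)=0 .
\end{equation}

{\em Step 4: a field contradicting (\ref{balance}).} Choose internal sets $\mathcal G_1\subset\mathcal G_2\subset\dots\subset\mathcal G$ with $\omega(\mathcal G_r)\ge1-8^{-r}$. By saturation, there is an internal function $\gamma$ which is equal to $1$ on $\mathcal G_1$, equal to $-r$ on $\mathcal G_r\setminus\mathcal G_{r-1}$, and negative and infinite elsewhere. Note that $\int\st\gamma\,d\omega>0$.

Consider the internal selection problem given by the sets $T_z$, $z\in\CC^n$, and the sets $\{\xi\in\CC^n:f_x(\re\xi)\ge\gamma(x)\}$, where $x$ runs through the copies of $S_n\cap\R^n$. The pseudometric is the Euclidean distance. Take any $N_0$ indices. Apply Lemma \ref{sard} to the zero modes attached to those of them that lie in $\mathcal G$, and multiply $D$ by a large real constant. By (\ref{fd}), we get $f_x(\pa_Dx)\ge1\ge\gamma(x)$ at these points. At the other points $x$, the inequality $f_x(\pa_Dx)\ge\gamma(x)$ holds because its left-hand side is finite. By (\ref{der}), $\pa_D$ is thus a selection on these indices, with finite Lipschitz constant. Such a selection then also exists over $\Rs$.

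The set of the $\kappa$ such that any $N_0$ indices have a $\kappa$-Lipschitz selection is internal and contains all the positive infinite numbers, so that it contains a finite one. Theorem \ref{fs} provides an internal stratified field with finite Lipschitz constant, whose real part $Y$ satisfies $f_x(Y(x))\ge\gamma(x)$ for all $x$. This contradicts (\ref{balance}).
\end{proof}

We can now state and prove the main theorem.

\begin{thm}\label{main}
Let $\Omega\subset\R^n$ be open and semialgebraic, and let $V$ be a semialgebraic function satisfying (\ref{hyp}). There is a closed set $\mathcal T\subset\R$, with $\mathcal T\setminus\mathcal E$ countable, outside which $H$ has no singular continuous spectrum and its eigenvalues are isolated from each other and of finite multiplicity.

The set $\mathcal E$ is countable in each of the following cases:
\begin{enumerate}[(i)]
\item $n=2$ or $n=3$;
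\item $n$ is arbitrary, and $\Omega$ and $V$ are determined by the signs of finitely many affine functions.
\end{enumerate}
Whenever $\mathcal E$ is countable, the singular continuous spectrum of $H$ is empty and the closure of its set of eigenvalues is countable.
\end{thm}
\begin{proof}
Let $E\notin\mathcal N\cup\mathcal E$. Take $X$ and $k$ as in Lemma \ref{mourre}, and $F_s$ as in Lemma \ref{motion}. Estimate (\ref{mou}) extends to complex $u$, by separating real and imaginary parts. Define $B_{s,z}:H_0^1(\Omega)\to H^{-1}(\Omega)$ by
$$\langle B_{s,z}u,v\rangle:=\int_\Omega\Big({}^tdF_s^{-1}\nabla u\cdot{}^tdF_s^{-1}\nabla\bar v+(V\circ F_s-z)u\bar v\Big)\det dF_s .$$
By Lemma \ref{motion} and (\ref{hyp}), this is a holomorphic family of bounded operators, with $B_{0,z}=H-z$. For small $\vartheta>0$ and $z$ near $E$,
$$\im\langle B_{-i\vartheta,z}u,u\rangle=-\vartheta\,\delta_X(u)-\im z\,\|u\|_{L^2}^2+O\big(\vartheta^2+\vartheta|z-E|\big)\|u\|_{H^1}^2 ,$$
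and $B_{-i\vartheta,z}-(H-E)$ has norm $O(\vartheta+|z-E|)$. Inserting this in (\ref{mou}), we find $r>0$ such that, for $0<\vartheta<r$ and $z$ in
$$\mathcal U:=\{|z-E|<r,\ \im z>-\vartheta/(4k)\},$$
we have
$$\|u\|_{H^1}\le C_\vartheta\|B_{-i\vartheta,z}u\|_{H^{-1}}+C\|u\|_{L^2(B(0,k))}.$$
By Rellich's theorem, $B_{-i\vartheta,z}$ is thus semi-Fredholm on $\mathcal U$. Choose $\vartheta$ so small that $B_{s,z}$ is invertible for $|s|<2\vartheta$ and $z$ near $E+ir/2$. The index is then zero on $\mathcal U$ and, by the analytic Fredholm theorem, $B_{-i\vartheta,z}^{-1}$ is meromorphic there, with polar parts of finite rank.

Let $f$ and $g$ be products of polynomials with $e^{-x\cdot x}$, and put $f_s:=(f\circ F_s)\det dF_s$. Since $|F_s(x)-x|\le C|s||x|$, the map $s\mapsto f_s\in L^2(\Omega)$ is holomorphic for small $s$. For $z$ near $E+ir/2$,
$$\int_\Omega g\,(H-z)^{-1}f=\int_\Omega g_s\,B_{s,z}^{-1}f_s .$$
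Indeed, this is a change of variables when $s$ is real, and both sides are holomorphic in $s$. Taking $s=-i\vartheta$, we continue the left-hand side meromorphically from the upper half-plane to $\mathcal U$, with poles in a discrete set independent of $f$ and $g$. These functions are dense in $L^2(\Omega)$. By Stone's formula, the spectrum of $H$ in $(E-r/2,E+r/2)$ is absolutely continuous, apart from finitely many eigenvalues of finite multiplicity. We define $\mathcal T$ as the complement of the union of these intervals. The last assertion follows, since a countable set carries no continuous measure.

It remains to check (i) and (ii). If $n=2$ then $\mathcal E=\emptyset$. Let $n=3$, and let $x\in\Rs^3$ represent a sequence that defines a two-dimensional cross-section. If $x$ has class at least $2$, the limit is invariant under a plane. The cross-section is then invariant under a line and has no eigenvalue. Otherwise, $x$ is at finite distance from the curve $Z^1$. Each branch of this curve at infinity is parametrized by a Puiseux series in one of the coordinates, with bounded derivative. Giving real values to this coordinate and taking real parts, we get finitely many semialgebraic arcs of $\R^3$, and $x$ is at finite distance from one of them. Along such an arc, the translates of $\dist(\cdot,\R^3\setminus\Omega)$ and of $V$ converge pointwise in $[-\infty,\infty]$, since semialgebraic functions of one variable are eventually monotone. Up to translation, there are therefore finitely many limits of class $1$. Each of them either has a single line of invariance or is invariant under a plane, so that $\mathcal E$ is countable.

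In case (ii), along a subsequence, each of the affine functions either converges or tends to $\pm\infty$. The finite limits are the values of the corresponding functions at a common point, because affine maps have closed image. The limit pair is thus a translate of the pair obtained by freezing the signs of the other functions. There are finitely many such pairs, and $\mathcal E$ is again countable.
\end{proof}

\begin{rem}\label{last}
The dimension of the cross-sections is restricted because of Lemma \ref{sard}. Its proof uses that the parameters for which a zero mode exists form an analytic set near a generic point, even when $0$ belongs to the essential spectrum. We cannot prove this for eigenvalues located at a threshold of a cross-section of dimension two or more. Whether $H$ can have singular continuous spectrum for $n\ge4$ is therefore left open.
\end{rem}

\end{document}
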